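# $p$-adic periods and Mordell–Weil groups in towers of function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an abelian variety with ample Hodge bundle, over the function field of a curve in characteristic zero, has finite rank in several classes of $p$-adic Lie towers. These include the Kummer towers and the modular tower. The proof attaches a differential form to the tower by means of periods modulo $p^n$, and compares this form with Manin's map.

**Contents.** 1. Introduction — 2. Ramification at points of type 2 — 3. Construction of the period form of a tower — 4. Finiteness of the rank — 5. Applications — 6. Remarks and open questions

## 1. Introduction

This paper studies a geometric counterpart of Mazur's conjecture that Mordell–Weil ranks are bounded in cyclotomic towers.

Throughout, $p$ is a prime, $k$ is an algebraically closed field of characteristic $0$, and $X$ is a smooth projective connected curve over $k$ with function field $K$. Let $K_\infty/K$ be a Galois extension, unramified outside a finite set $S\subset X$, whose group $G$ is a $p$-adic Lie group with Lie algebra $\mathfrak g$. Let $A$ be an abelian variety over $K$. It extends to a semi-abelian scheme on some finite cover of $X$, and its *Hodge bundle* $\omega_A$ is the dual of the Lie algebra of that scheme. Ampleness of $\omega_A$ does not depend on the cover.

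If $A$ has no isotrivial factor, the Lang–Néron theorem applies at each finite level of the tower. The problem is whether $A(K_\infty)$ has finite rank. Earlier results are of three kinds.

a) *Universal families.* — Shioda [Sh1], Silverberg [Sb] and Mok–To [MT] proved finiteness of the Mordell–Weil groups of universal families over congruence covers. Here $A$ and the tower come from the same moduli problem.

b) *Kummer towers.* — Boundedness of the rank over the fields $k(t^{1/n})$ was proved for special elliptic curves by Shioda [Sh2], Stiller [St], Fastenberg [Fa] and Berger [Be], and for special Jacobians by Ulmer–Zarhin [UZ]. It fails in positive characteristic [U].

c) *General towers.* — Silverman [Sv] and Ellenberg [E] obtained bounds which grow with the level. Ellenberg raised the question of boundedness for elliptic curves in $p$-adic Lie towers. He answered it over $\mathbf C(t^{1/p^\infty})$ under conditions on an auxiliary Galois representation.

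We prove the following theorem, in which $A$ has arbitrary dimension and may have good reduction everywhere.

**Theorem 1.1.** *Suppose that $\omega_A$ is ample and that $\mathfrak g$ is spanned by the Lie algebras of the inertia subgroups of $G$. Then $A(K_\infty)$ has finite rank in each of the following cases.*

1. *$\mathfrak g$ has an abelian ideal with nilpotent quotient.*
2. *$\mathfrak g$ is simple of dimension $3$.*
3. *$\mathfrak g$ is arbitrary, $A$ has good reduction outside $S$, the extension $K_\infty(A[p])/K$ is pro-$p$, and the marked curve $(X,S)$ has good reduction for some embedding of $k$ in a complete valued extension of $\mathbf Q_p$.*

*In cases 1 and 2, which together cover all $G$ of dimension at most $3$, the group $A(K_\infty)$ is finitely generated modulo torsion.*

**Corollary 1.2.** *If $\omega_A$ is ample, then for every prime $p$ the groups*
$$A\big(K(E[p^\infty])\big)\qquad\text{and}\qquad A\big(K(f_1^{1/p^\infty},\dots,f_s^{1/p^\infty})\big)$$
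*are finitely generated modulo torsion. Here $E$ is any non-isotrivial elliptic curve over $K$ and $f_1,\dots,f_s\in K^\times$.*

The Hodge bundle is the sum of an ample bundle and a unitary flat bundle (Fujita; see [Ko], [CD]). It is therefore ample whenever the complex monodromy representation has no nonzero unitary summand. This holds for all non-isotrivial elliptic curves. It also holds if the monodromy is Zariski dense in the symplectic group, or if every geometrically simple factor of $A$ degenerates somewhere.

Our main tool is a $\mathfrak g$-valued differential form $\theta$ on the tower. We build it from the periods $d\log a \bmod p^n$ of Kummer classes, as used by Coleman [C1] and, for covers of curves, by Lepage [Le]. It plays the role of the geometric Sen operator ([Se], [P], [RC]), although we use no result of that theory.

Where $\theta$ does not vanish, the local divisibility of a point of high level is measured by its image under Manin's map. Ampleness and the maximum principle then make the point too divisible. Two further ideas are borrowed. One is the cofinite generation of Selmer groups, as in [E]. The other is that deep inertia moves points very little, as in Amoroso–Dvornicich [AD].

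The general criterion is Theorem 4.2. It does not settle the problem for all towers; see §6.

## 2. Ramification at points of type 2

**2.1.** Let $C$ be a complete algebraically closed extension of $\mathbf Q_p$ with $|C^\times|=\mathbf R_{>0}$. We normalize $|p|=p^{-1}$ and $v(p)=1$, and fix compatible roots of unity $\zeta_{p^n}$.

A *field of type 2* is the completed residue field $F=\mathcal H(w)$ of a point of type 2 on a Berkovich curve over $C$. We use the following standard facts [Te, §6.3].

- Finite extensions of $F$ are of type 2, and their degree equals their residue degree.
- Call $t\in\mathcal O_F$ a *parameter* if its residue is not a $p$-th power. Then $F$ is finite and unramified over the completion of $C(t)$. In particular, the operators $\partial_t^{[j]}=\partial_t^j/j!$ have norm at most $1$.

The line of continuous differentials of $F/C$ carries the norm $\|\cdot\|_F$ dual to the operator norm on derivations. We write $v_F$ for the associated valuation. Thus $\|dx\|_F\le|x|$, and $\|dt\|_F=1$ for a parameter $t$.

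For a finite extension $F'/F$, define $\delta(F'/F)\geq 0$ by $v_{F'}=v_F+\delta(F'/F)$. It is additive in towers and zero for unramified extensions.

**Lemma 2.2.** *If $F'/F$ is finite abelian of exponent dividing $p^j$, then $\delta(F'/F)\le j+1$.*

*Proof.* Let $t$ be a parameter of $F$. Consider the Taylor homomorphism $x\mapsto\sum_i\partial_t^{[i]}x\,T^i$ from $F'$ to $F'[[T]]$. It sends $a\in F^\times$ into $a(1+T\mathcal O_F[[T]])$. Since $F'$ is generated by $p^j$-th roots, all its Taylor series converge on $|T|\le R$ for any $R<p^{-j-1/(p-1)}$.

The Gauss norm of radius $R$ then induces an absolute value on $F'$ extending that of $F$. By uniqueness it is the given one, so $|\partial_tx|R\le|x|$. ∎

The inertia group of a finite Galois extension of $F$ is a $p$-group. Hence $\delta(F'/F)$ is bounded in terms of $[F':F]$ for every finite extension.

**Lemma 2.3.** *Let $n\ge1$ and $a\in F^\times$ satisfy $v_F(d\log a)\le n/4$. Put $F'=F(a^{1/p^n})$ and $\rho=p^{-1/(p(p-1))}$. Then:*

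1. *$[F':F]\ge p^{n/2}$, and $n\le v_{F'}(d\log a)<n+1$.*
2. *An element $\gamma$ of order $p$ in $\operatorname{Gal}(F'/F)$ satisfies $|\gamma x-x|\le\rho|x|$ for all $x\in F'$.*
3. *Let $\partial$ be a continuous $C$-derivation of $F$, and let $\Lambda$ be the norm of its extension to $F'$. If $y\in F'$ and $\sum_{i=0}^{p-1}\gamma^iy=0$, then*
$$(c\Lambda)^j|y|\le|\partial^jy|\le\Lambda^j|y|\qquad(j\ge0),$$
*where $c>0$ depends only on $p$.*

*Proof.* Consider first one step $F_1=F(\beta)$, with $\beta^p=b\in F^\times$. Put $\tau=v_F(d\log b)$ and $\tau_1=v_{F_1}(d\log\beta)\ge 0$. If the step is trivial or unramified, then $\tau_1=\tau-1$.

Otherwise the residue extension is inseparable of degree $p$. Take a best approximation to $\beta$ in $F$. This gives
$$\beta=u(\kappa+\mu t),$$
where $u\in F$, $\mu\in C$, and $t\in\mathcal O_{F_1}$ has residue outside the residue field of $F$. Moreover either $(\kappa,\mu)=(0,1)$, or $\kappa=1$ and $|\mu|<1$. The element $t$ is a parameter of $F_1$, and $1,t,\dots,t^{p-1}$ is an orthonormal basis over $F$. A generator $\gamma$ of the Galois group satisfies
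$$v(\gamma t-t)=\tfrac1{p-1}-v(\mu)>0 .$$

It follows that $b/u^p=\kappa+\mu^pt'$, where $t'\in F$ has the same residue as $t^p$ and so is a parameter of $F$. The form $d\log(b/u^p)$ has valuation $p\,v(\mu)$ in $F$ and $1+v(\mu)$ in $F_1$. Therefore
$$\tau_1=\tau-(p-1)v(\mu),\qquad \min(\tau,1)=\min(p\,v(\mu),1).$$

Thus, if $\tau\ge1$, then $\tau_1\le\tau-\frac12$. If $\tau<1$, then the step has degree $p$, $\tau_1=\tau/p$, and $|\gamma t-t|\le\rho$. Among the $n$ steps from $F$ to $F'$, at least the last $n/2$ are of the second kind. This proves 1 and 2.

For 3, let $t$ be a parameter of $F'$. Taylor's formula
$$\gamma y=\sum_i\partial_t^{[i]}y\,(\gamma t-t)^i$$
holds because both sides are homomorphisms which agree on the completion of $C(t)$ and on the residue field. Since $i\partial_t^{[i]}=\partial_t^{[i-1]}\partial_t$, we obtain
$$|\gamma y-y|\le(\max_i i\rho^i)\,|\partial_ty|.$$
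On the other hand, $py=\sum_i(y-\gamma^iy)$ gives $|py|\le|\gamma y-y|$. Since $\partial=\partial(t)\partial_t$ and $\Lambda=|\partial t|$, this proves the case $j=1$. As $\partial$ commutes with $\gamma$, we may iterate. ∎

**Definition 2.4.** For an abelian variety $A$ over a field $L$ and $P\in A(L)$, put
$$\nu(P,L)=\inf\{p^{-j}:\ j\ge0,\ P\in p^jA(L)+A(L)_{\rm tors}\}.$$
The condition on $j$ says that $P\otimes p^{-j}=0$ in $A(L)\otimes\mathbf Q_p/\mathbf Z_p$.

**Lemma 2.5.** *Keep the hypotheses of Lemma 2.3. Let $\mathcal G$ be a semi-abelian scheme over $\mathcal O_F$ whose generic fibre $A$ is abelian of dimension $g$ and whose special fibre has split toric part. Let $F''/F$ be a Galois extension containing $F'$, with $\operatorname{Gal}(F''/F')$ topologically generated by $d$ elements. Assume that $p^{n/2}>4gd$.*

*Let $P\in A(F')$ have infinite order and satisfy $\sum_{i=0}^{p-1}\gamma^iP=0$. Then a nonzero multiple of $P$ lies in the kernel of reduction modulo $p^2$. For the norm defined by $\operatorname{Lie}\mathcal G$, we have*
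$$0<c^{-1}|\log P|\le\nu(P,F'')\le c\,|\log P|,$$
*where $c$ depends only on $p$.*

*Proof.* In Raynaud's uniformization [BL], the quotient of $A(F')$ by $\mathcal G(\mathcal O_{F'})$ is represented by points of the split torus. These can be taken with coordinates in $C$, since $|C^\times|=\mathbf R_{>0}$. Hence $A(F')=A(F)+\mathcal G(\mathcal O_{F'})$.

By Lemma 2.3(2), for any $Q\in A(F')$ the point $(\gamma-1)Q$ therefore reduces to zero modulo $\{|x|\le\rho\}$. So there is an integer $e$, depending only on $p$, such that $p^e(\gamma-1)Q$ lies in the kernel of reduction modulo $p^2$. The logarithm identifies this kernel with $p^2\operatorname{Lie}\mathcal G\otimes\mathcal O_{F'}$.

Since $pP=\sum_i(1-\gamma^i)P$, the logarithm of $P$ is defined, and it is nonzero. If $|\log P|\le p^{-j-2}$, then $P-p^j\exp(p^{-j}\log P)$ is torsion. This gives the upper bound for $\nu$.

For the lower bound, suppose that $P\otimes p^{-j}$ vanishes over $F''$, with $j\ge1$. By Kummer theory, the kernel of
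$$A(F')\otimes\mathbf Q_p/\mathbf Z_p\longrightarrow A(F'')\otimes\mathbf Q_p/\mathbf Z_p$$
embeds in $H^1(\operatorname{Gal}(F''/F'),A(F'')[p^\infty])$. This is a subquotient of $(\mathbf Q_p/\mathbf Z_p)^{2gd}$, so its finite subgroups have at most $2gd$ generators.

The $\operatorname{Gal}(F'/F)$-module generated by $P\otimes p^{-j}$ lies in this kernel. It is a finite quotient of $\mathbf Z_p[\zeta]$, where $\zeta$ has order $[F':F]$. The ramification index of this ring exceeds $2gd$, so the quotient is killed by $p$. Thus $P\equiv p^{j-1}Q$ modulo torsion, with $Q\in A(F')$. It follows that
$$|p\log P|\le|\log(\gamma-1)P|=p^{1-j}|\log(\gamma-1)Q|\le p^{e-j}.$$
The resulting bound also holds for $j=0$, by the second paragraph. ∎

## 3. Construction of the period form of a tower

**3.1.** In §§3 and 4 we assume that $k=C$, that $S\ne\emptyset$, and that $G$ is pro-$p$.

Choose an open normal uniform subgroup $G_0$, with Lie lattice $\mathfrak g_0\subset\mathfrak g$, and put $G_n=\exp(p^n\mathfrak g_0)$. The logarithm identifies $G_n/G_{2n}$ with $p^n\mathfrak g_0/p^{2n}\mathfrak g_0$. Every closed subgroup of $G_0$ has at most $\dim G$ topological generators [DDMS].

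Let $K_n$ be the fixed field of $G_n$ and $X_n$ its curve. The group $G$ acts on the compact space $X_\infty^{\rm an}=\varprojlim X_n^{\rm an}$, transitively on the fibres over $X^{\rm an}$. For a point $x=(x_n)$, put $F_x=\bigcup_n\mathcal H(x_n)$.

Apply Lemma 2.2 to the abelian layers $G_0/G_1,\ G_1/G_2,\ G_2/G_4,\dots$. If $x$ lies above a point $w\in X^{\rm an}$ of type 2, we get
$$\delta(\mathcal H(x_n)/\mathcal H(w))\le n+O(\log n),\tag{3.1.1}$$
uniformly in $x$.

Choose a semistable model of $X$ on which $S$ specializes to distinct smooth points, and let $\Gamma\subset X^{\rm an}$ be its skeleton [BPR]. This is a finite graph of points of type 2. Its complement is a disjoint union of open discs, each containing at most one point of $S$. Write $\Gamma_n$ and $\Gamma_\infty$ for the inverse images of $\Gamma$.

The logarithmic dualizing sheaf of the model gives a metric $|\cdot|$ on $\mathcal L=\Omega^1_X(\log S)$. We use the same notation for pullbacks. On $X_n$, the bundle $\mathcal L$ is again the sheaf of logarithmic differentials.

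We use the maximum principle in the following form. Let $W$ be a proper compact subset of the analytification of a connected projective curve, and let $\Phi$ be a rational function with no pole on $W$. Then $\max_W|\Phi|$ is attained on the topological boundary of $W$.

**Lemma 3.2.** *Let $Y\to X$ be a connected Galois cover of $p$-power degree, unramified outside $S$. Every connected component of the inverse image of $X^{\rm an}\setminus\Gamma$ has exactly one boundary point.*

*Proof.* Let $\tilde D$ be a component above a disc $D$, and let $H$ be its stabilizer. The $p$-group $H$ permutes the ends of $\tilde D$ transitively. If there are several ends, their stabilizers lie in a normal subgroup $H'$ of index $p$. Then $\tilde D/H'\to D$ is connected of degree $p$ and splits over an annulus at the boundary of $D$.

Embed $D$ in $\mathbf P^1$ and glue this cover to the trivial one. By GAGA we obtain a connected cover of $\mathbf P^1$ of degree $p$ with at most one branch point. This is impossible in characteristic $0$. ∎

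Consequently there are compatible equivariant retractions $\operatorname{ret}$ of all these covers onto the inverse images of $\Gamma$.

Let $R_j$ be the completion of $\bigcup_nH^0(X_n,\mathcal L^j)$ for the supremum norm. Each $s\in R_j$ defines a continuous function $|s|$ on $X_\infty^{\rm an}$.

**Lemma 3.3.** *Let $s\in R_j$.*

1. *We have $|s(x)|\le|s(\operatorname{ret}x)|$ for all $x$.*
2. *If $s$ vanishes at all points above some $w\in\Gamma$, then $s=0$.*

*Proof.* Suppose first that $s$ has finite level. The bundle $\mathcal L$ has a generator of norm $1$ on the closure of each disc $D$. So 1 follows from Lemma 3.2 and the maximum principle.

For a nonzero $c\in H^0(X,\mathcal L^i)$, the Poincaré–Lelong formula shows that the Laplacian of $\log|c|$ on $\Gamma$ has total variation $O(i)$. Its slopes are therefore $O(i)$. Hence $\sup|c|\le M^i|c(w)|$ for a fixed constant $M$.

Apply this to the coefficients $c_i\in H^0(X,\mathcal L^{ij})$ of the characteristic polynomial of $s$. The maximum of $|s|$ on a fibre is $\max_i|c_i|^{1/i}$, so
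$$\sup|s|\le M^j\max_{x\mapsto w}|s(x)|.$$
Both inequalities pass to the completion. ∎

**3.4. Periods modulo $p^n$.** For $\xi\in\mathfrak g_0^\vee$, consider the character
$$\chi_{\xi,n}:G_n\longrightarrow\mathbf Z/p^n,\qquad g\longmapsto p^{-n}\xi(\log g).$$
Let $a=a_{\xi,n}\in K_n^\times$ be a Kummer generator of it. Outside $S$, the multiplicities of $\operatorname{div}a$ are divisible by $p^n$.

Take a semistable model of $X_n$ which separates the support of $\operatorname{div}a$ and the points above $S$. By duality, every family of integral residues at these points with sum zero is realized by a section of the logarithmic dualizing sheaf. Since $S\neq\emptyset$, there is such a section $\eta$ with residue $p^{-n}\operatorname{ord}_y(a)$ at each $y$ not above $S$. Put
$$\varpi_{\xi,n}=d\log a-p^n\eta\ \in H^0(X_n,\mathcal L).$$
The logarithmic dualizing sheaf is étale locally generated by forms $du$ or $du/u$ with $u$ integral. Thus, at every point $y$ of type 2,
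$$v_{\mathcal H(y)}(\varpi_{\xi,n}-d\log a)\ge n.\tag{3.4.1}$$
This congruence is unchanged when $a$ is multiplied by a $p^n$-th power in $\mathcal H(y)$.

**Proposition 3.5.** *The limit*
$$\theta_\xi=\lim_n p^n\varpi_{\xi,n}\in R_1$$
*exists, uniformly in $\xi\in\mathfrak g_0^\vee$. It extends to a $G$-equivariant linear map $\theta:\mathfrak g^\vee\to R_1$. If $\mathfrak g$ is spanned by the Lie algebras of the inertia groups above $S$, then $\theta$ is injective.*

*Proof.* On $G_{n+1}$ we have $\chi_{\xi,n}\equiv p\chi_{\xi,n+1}\pmod{p^n}$. By (3.4.1), the form
$$p^{n+1}\varpi_{\xi,n+1}-p^n\varpi_{\xi,n}$$
has $v_{\mathcal H(y)}\ge2n$ at every $y\in\Gamma_{n+1}$. On $\Gamma$, the model metric agrees with the norms of §2.1. By (3.1.1) and Lemma 3.3(1), the supremum norm of this form is therefore at most $p^{-n+O(\log n)}$. This proves convergence.

The same estimate applies to the linear relations among the characters and to their behaviour under conjugation. It gives linearity and equivariance.

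Let $x$ lie above a point of $S$, and let $u$ be a local coordinate of $X$ at that point. Let $\gamma$ be the inertia generator determined by the $\zeta_{p^n}$, and let $e_n=O(p^n)$ be the ramification index at $x_n$. The residue of $\varpi_{\xi,n}$ at $x_n$ is congruent modulo $p^n$ to
$$\chi_{\xi,n}(\gamma^{e_n})=p^{-n}e_n\xi(\log\gamma).$$
The form $du/u$ has residue $e_n$ there. In the limit,
$$\theta_\xi(x)=\xi(\log\gamma)\,du/u .$$
This proves the last assertion. ∎

For $x\in\Gamma_\infty$, let $\mathfrak a(x)\subset\mathfrak g$ be the orthogonal of $\{\xi:\theta_\xi(x)=0\}$. We have $\mathfrak a(gx)=\operatorname{Ad}(g)\mathfrak a(x)$.

**Lemma 3.6.** *The subspace $\mathfrak a(x)$ is a Lie subalgebra. It is nonzero if $\theta\ne0$.*

*Proof.* Let $D_x$ be the stabilizer of $x$. If $\xi$ kills $\operatorname{Lie}D_x$, then $a_{\xi,n}$ is a $p^n$-th power in $\mathcal H(x_n)$. By (3.4.1) and (3.1.1), $\theta_\xi(x)=0$. So $\mathfrak a(x)$ is a $D_x$-stable subspace of $\operatorname{Lie}D_x$, hence an ideal of it.

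If $\mathfrak a(x)=0$, then every $\theta_\xi$ vanishes on the fibre $Gx$. Lemma 3.3(2) gives $\theta=0$. ∎

## 4. Finiteness of the rank

**Definition 4.1.** Let $B_\xi=\{x\in\Gamma_\infty:\theta_\xi(x)=0\}$. We say that $\xi$ is *separated* if, for some $n$, the set $B_\xi$ is a union of connected components of the compact set $G_nB_\xi$. The same then holds for all larger $n$.

**Theorem 4.2.** *Keep the hypotheses of §3.1. Suppose that $A$ has good reduction outside $S$, that $A[p^2]$ is rational over $K_0$, and that $\omega_A$ is ample. If $\theta$ is injective and every nonzero $\xi\in\mathfrak g^\vee$ is separated, then $A(K_\infty)$ has finite rank.*

The proof occupies the rest of this section. The level structure makes $A$ semistable over $X_0$. We regard $\omega_A$ and its dual $\operatorname{Lie}A$ as bundles on $X_0$, with fixed model metrics. We write $\nu_P(x)=\nu(P,F_x)$.

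**Lemma 4.3.**

1. *For $P\in A(K_\infty)$ and $x$ above a point of type 2, we have $\nu_P(x)\le\nu_P(\operatorname{ret}x)$.*
2. *Every nonempty subset $\Omega\subset\Gamma_n$ contains a nonempty finite subset $\Sigma$ such that, for all $P\in A(K_\infty)$,*
$$\sup_{x\text{ above }\Omega}\nu_P(x)=\sup_{x\text{ above }\Sigma}\nu_P(x).$$

*Proof.* Let $\tilde K$ be the maximal pro-$p$ extension of $K$ unramified outside $S$. All solutions $Q$ of equations $p^{i+j}Q=p^iP$ are defined over $\tilde K$. Lift $x$ to a point $\tilde x$ of the tower of $\tilde K$.

We have $\nu_P(x)\le p^{-j}$ exactly when, for some $i$, one of these solutions is fixed by the stabilizer of $\tilde x$ in $\operatorname{Gal}(\tilde K/K_\infty)$. This stabilizer is contained in that of $\operatorname{ret}\tilde x$. This proves 1.

For 2, let $U_n$ be the inverse image of $X\setminus S$ in $X_n$. Kummer theory embeds
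$$M=A(K_\infty)\otimes\mathbf Q_p/\mathbf Z_p$$
in $H^1(U_\infty,A[p^\infty])$. The groups $H^1(U_n,A[p])$ and $H^2(G_n,A[p])$ are finite, so $H^1(U_\infty,A[p])^{G_n}$ is finite.

By Nakayama's lemma, $H^1(U_\infty,A[p])$ is cofinitely generated over $\mathbf Z_p[[G_n]]$. The same then holds for its subquotient $M[p]$, and hence for $M$. This ring is noetherian [La], so $M$ is artinian.

For $w\in\Omega$, let $M_w\subset M$ consist of the classes which vanish over $F_x$ for every $x$ above $w$. This is a $G_n$-submodule. Since $M$ is artinian, the intersection of all the $M_w$ is a finite intersection. This proves 2. ∎

**4.4. Manin's map.** Choose a nonconstant $u\in K_0$ and put $\partial=d/du$. Choose a $K_0$-basis $\omega_1,\dots,\omega_g$ of invariant differentials on $A$. Take monic operators $L_j\in K_0[\partial]$, all of the same order $r\ge1$, such that $L_j$ kills the class of $\omega_j$ under the Gauss–Manin connection.

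Fix a finite set $T\subset X_0$ containing the points above $S$. We require that, outside $T$, the form $du$ and the $\omega_j$ are bases and the $L_j$ are regular.

We recall Manin's homomorphisms $\mu_j$ ([Ma], [C2]). A point $P\in A(K_n)$ defines an extension with connection
$$0\to\mathcal O\to H^1_{\rm dR}([\mathbf Z\xrightarrow{P}A])\to H^1_{\rm dR}(A)\to0.$$
The form $\omega_j$ has a canonical lift to this extension. Applying $L_j$ to the lift gives $\mu_j(P)\in K_n$. This function is additive in $P$ and regular outside $T$.

Suppose that $P$ lies locally in an open polydisc around the zero section. Integration from $0$ to $P$ is then a horizontal splitting of the extension. Hence
$$\mu_j(P)=L_j\big(\omega_j(\log P)\big).\tag{4.4.1}$$
By additivity, this also holds when only a nonzero multiple of $P$ lies in the polydisc. Put
$$f_P=\sum_j\mu_j(P)\,\omega_j^\vee\otimes du^{r}.$$
It is a rational section of $\operatorname{Lie}A\otimes\mathcal L^r$, regular outside $T$.

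Say that a point $P$ of infinite order has *type* $(\xi,n)$ if:

- $\chi_{\xi,n}\neq0$ and $P$ is fixed by $\ker\chi_{\xi,n}$;
- $P$ has trace zero under the subgroup of order $p$ of the cyclic group $G_n/\ker\chi_{\xi,n}$.

**Proposition 4.5.** *There is a constant $c_0$ with the following property. Let $\Delta\subset X^{\rm an}$ be a finite set of points of type 2, let $\varepsilon>0$, and let $n$ be large in terms of $\Delta$ and $\varepsilon$. If $P$ has type $(\xi,n)$, and $x$ lies above $\Delta$ and satisfies $|\theta_\xi(x)|\ge\varepsilon$, then*
$$0<c_0^{-1}\nu_P(x)\le\frac{|p^{2nr}f_P(x)|}{|\theta_\xi(x)|^r}\le c_0\,\nu_P(x).$$

It is essential below that $c_0$ is independent of $\Delta$ and $\varepsilon$.

*Proof.* By Gabber's lemma [D2], there is a finite cover $X'\to X_0$ such that $A$ extends to a semi-abelian scheme $\mathcal G$ on a proper $\mathcal O_C$-model of $X'$. We may assume that $A[\ell]$ is rational on $X'$ for an odd prime $\ell\ne p$. The toric parts of the reductions at points of type 2 are then split.

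The metric defined by $\operatorname{Lie}\mathcal G$ and our fixed metric have bounded ratio on the compact space $X'^{\rm an}$. The symbol $\asymp$ will mean equality up to factors bounded in terms of these fixed data only.

Let $F$ be a compositum of $\mathcal H(x_n)$ and $\mathcal H(w')$, where $w'\in X'^{\rm an}$ lies above $x_0$. Its degree over $\mathcal H(x_n)$ is bounded. Put $a=a_{\xi,n}$.

For large $n$, Proposition 3.5 gives $|\varpi_{\xi,n}(x)|=p^n|\theta_\xi(x)|$. By (3.1.1), $v_F(\varpi_{\xi,n})=O(\log n)$, with an implied constant depending on $\Delta$ and $\varepsilon$. Then (3.4.1) gives
$$v_F(d\log a)\le n/4,\qquad |d\log a\,(x)|=p^n|\theta_\xi(x)|.$$

Lemmas 2.3 and 2.5 thus apply to $F'=F(a^{1/p^n})$ and $F''=FF_x$. Taking traces from $F''$ to $F_x$ shows that $\nu(P,F'')\asymp\nu_P(x)$. Hence
$$\nu_P(x)\asymp|\log P|>0.\tag{4.5.1}$$

The norm of $\partial$ on $F'$ is $\Lambda=\|du\|_{F'}^{-1}$. By Lemma 2.3(1),
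$$\Lambda\,|du(x)|=\frac{|d\log a\,(x)|}{\|d\log a\|_{F'}}\asymp p^{2n}|\theta_\xi(x)|.\tag{4.5.2}$$
In particular, $\Lambda$ tends to infinity with $n$.

Let $y$ be the coordinate vector of $\log P$ in a basis of $\operatorname{Lie}\mathcal G$ at $w'$. Its entries have trace zero under the element $\gamma$ of order $p$. By (4.4.1), the coordinates of $f_P/du^r$ in this basis are
$$\partial^ry+\sum_{j<r}M_j\,\partial^jy,$$
where the matrices $M_j$ depend only on $w'$. There are finitely many possible $w'$. For large $n$, Lemma 2.3(3) shows that the first term dominates and has norm $\asymp\Lambda^r|y|$. Now apply (4.5.1) and (4.5.2). ∎

**4.6. A sequence of new points.** Suppose from now on that $A(K_\infty)$ has infinite rank. Since $\omega_A$ is ample, $A$ has no isotrivial factor, so each $A(K_m)$ is finitely generated. Hence, for infinitely many $m$, the group $G_{m-1}$ acts nontrivially on $A(K_m)\otimes\mathbf Q$.

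For such an $m$, put $n=\lceil m/2\rceil$. Decompose $A(K_m)\otimes\mathbf Q$ under the abelian group $G_n/G_m$, and choose an irreducible summand on which $G_{m-1}$ acts nontrivially. A suitable multiple of a nonzero vector in this summand is a point of type $(\xi,n)$, for some $\xi\in\mathfrak g_0^\vee\setminus p^2\mathfrak g_0^\vee$.

By compactness, we obtain points $P_i$ of type $(\xi_i,n_i)$ with
$$n_i\to\infty,\qquad\xi_i\to\xi\ne0.$$
Write $\nu_i=\nu_{P_i}$ and $B=B_\xi$.

Let $\sigma$ be the canonical section of $\mathcal O(T)$, with a model metric such that $|\sigma|\le1$. Put
$$h=|\theta_\xi|\,|\sigma|.$$
Finally, use ampleness to fix $N$ such that both
$$\operatorname{Sym}^N\omega_A\otimes\mathcal L^{-1}(-T)\qquad\text{and}\qquad\operatorname{Sym}^N\omega_A$$
are generated by finitely many global sections.

**Lemma 4.7.** *There is a constant $c_1$ with the following property. Let $\Gamma'\subset\Gamma_m$ be a finite union of closed segments and points, with boundary $\partial\Gamma'$ in $\Gamma_m$ and inverse image $\Gamma'_\infty$. Let $\varepsilon>0$, and put*
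$$W=\{x\in X_\infty^{\rm an}:\ \operatorname{ret}x\in\Gamma'_\infty,\ h(x)\ge\varepsilon\}.$$
*There is a subset $W'\subset W$, lying above finitely many points of type 2, such that:*

1. *every point of $W'$ either lies above $\partial\Gamma'$ or satisfies $h=\varepsilon$;*
2. *if $\alpha=1/(Nq)$ for an integer $q\ge1$, if $\Delta\subset X^{\rm an}$ is a finite set of points of type 2, and if $i$ is large enough, then*
$$\nu_i(x)h(x)^\alpha\le c_1\sup_{W'}\nu_ih^\alpha\qquad\text{for all }x\in W\text{ above }\Delta.$$

*Proof.* Choose a section $b$ of $\mathcal L$ of finite level with $\sup|b-\theta_\xi|<\varepsilon$. The condition $h\ge\varepsilon$ is equivalent to $|b||\sigma|\ge\varepsilon$, and it implies $|b|=|\theta_\xi|$. So $W$ is the inverse image of a compact set at finite level.

Let $W'$ be the inverse image of the boundary of that set. The function $\log(|b||\sigma|)$ is piecewise affine on a finite graph with finitely many rays, and locally constant elsewhere. The boundary is therefore a finite set of points of type 2, and it satisfies 1.

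Put
$$z_i=p^{2n_ir}f_{P_i}/b^r.$$
This is a rational section of $\operatorname{Lie}A$ with no pole on $W$. For large $i$, we have $|\theta_{\xi_i}|=|\theta_\xi|\geq\varepsilon$ on $W$. Proposition 4.5 then gives
$$c_0^{-1}\nu_i\le|z_i|\le c_0\nu_i$$
on $W'$ and at the points of $W$ above $\Delta$.

Let $e$ and $e'$ run through the chosen generators of the two bundles of §4.6. For a fixed constant $\kappa\ge1$, both $\max_e|e(z^N)|$ and $\max_{e'}|e'(z^N)|$ lie between $\kappa^{-1}|z|^N$ and $\kappa|z|^N$. The expressions
$$e(z_i^N)\,e'(z_i^N)^{q-1}\,b\,\sigma$$
are rational functions with no pole on $W$. The maximum principle gives, on $W$,
$$|z_i|^{Nq}h\le\kappa^{2q}\sup_{W'}|z_i|^{Nq}h.$$
So we may take $c_1=c_0^2\kappa^2$. ∎

**4.8. End of the proof of Theorem 4.2.** Since $\theta_\xi\ne0$, Lemma 3.3(1) gives $B\ne\Gamma_\infty$. Choose $n$ as in Definition 4.1, large enough that the complement $\Omega$ of the image of $B$ in $\Gamma_n$ is nonempty. Take $\Sigma\subset\Omega$ as in Lemma 4.3(2), and put
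$$N_i=\sup_{x\text{ above }\Sigma}\nu_i(x).$$
Then $\nu_i\le N_i$ on $\Gamma_\infty\setminus G_nB$. Above $\Sigma$, the function $h$ has a positive lower bound $h_0$. By Proposition 4.5, $N_i>0$ for large $i$.

*Step 1. Let $Z\subset\Gamma_\infty\setminus B$ be compact and lie above a finite subset of $\Gamma$. Then $\sup_Z\nu_i\le2c_1N_i$ for large $i$.*

No connected component of $G_nB$ meets both $B$ and $Z$. Since $G_nB$ is compact Hausdorff, it has an open and closed subset $O$ which contains $Z\cap G_nB$ and misses $B$.

The compact sets $Z\cup O$ and $G_nB\setminus O$ are disjoint. They therefore have disjoint images in some $\Gamma_m$. Choose $\Gamma'\subset\Gamma_m$ as in Lemma 4.7, a neighbourhood of the first image which misses the second. Then $\Gamma'_\infty$ contains $Z$ and misses $B$. Moreover, the points above $\partial\Gamma'$ lie outside $G_nB$.

On $\Gamma'_\infty$ we have bounds $0<h_1\le h\le h_2$. Choose first $\alpha=1/(Nq)$, and then $\varepsilon<h_1$, such that
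$$(h_2/h_1)^\alpha\le2,\qquad c_1(\varepsilon/h_1)^\alpha\le\tfrac12 .$$

Let $W'$ be given by Lemma 4.7, and let $\Delta\subset\Gamma$ be the finite image of $Z\cup\operatorname{ret}W'$. Let $M_i\le1$ be the supremum of $\nu_i$ on the points of $\Gamma'_\infty$ above $\Delta$.

At points of $W'$ above $\partial\Gamma'$, we have $\nu_i\le N_i$. At the other points of $W'$, we have $h=\varepsilon$, and $\nu_i\le M_i$ by Lemma 4.3(1). Lemma 4.7 therefore gives
$$M_i\le\max\big(2c_1N_i,\ M_i/2\big)$$
for large $i$. This proves Step 1.

*Step 2.* Choose $\varepsilon<h_0$ such that
$$2c_1^2(\varepsilon/h_0)^{1/N}<1.$$
Apply Lemma 4.7 with $\Gamma'_\infty=\Gamma_\infty$ and $q=1$. Now $h=\varepsilon$ on all of $W'$.

By Lemma 3.3(1), $|\theta_\xi|\ge\varepsilon$ on $\operatorname{ret}W'$. The closure of $\operatorname{ret}W'$ is thus a set $Z$ as in Step 1. By Step 1 and Lemma 4.3(1), $\nu_i\le2c_1N_i$ on $W'$ for large $i$. Lemma 4.7 now gives
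$$N_i\,h_0^{1/N}\le2c_1^2\,\varepsilon^{1/N}N_i .$$
This contradicts $N_i>0$, and Theorem 4.2 is proved. ∎

## 5. Applications

**5.1. Reduction of Theorem 1.1 to Theorem 4.2.** Embed $k$ in a field $C$ as in §2.1, using the given embedding in case 3. This does not change $G$, and it suffices to prove the theorem over $C$. We may assume $\mathfrak g\neq0$, so that $S\neq\emptyset$.

Replace $K_\infty$ by $K_\infty(A[p^2])$. In cases 1 and 2, add the places of bad reduction of $A$ to $S$. Choose $G_0$ acting trivially on $A[p^2]$. In cases 1 and 2, also replace $K$ by $K_0$, so that $G=G_0$.

These operations preserve $\mathfrak g$ and the hypothesis on inertia. By Proposition 3.5, $\theta$ is injective. For finiteness of the rank, it remains to show that every $\xi\ne0$ is separated. We write $B=B_\xi$.

In case 3, take the smooth model of $(X,S)$, so that $\Gamma$ is a point. Each $\Gamma_n$ is finite and is a retract of a connected space, so it is also a point. Lemma 3.3(1) gives $B=\emptyset$.

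For the other two cases we use the following observation.

**Lemma 5.2.** *Let $\mathcal E$ be a closed subset of a Grassmannian of $\mathfrak g$. Suppose that for each $x\in G_nB$ there is exactly one $E(x)\in\mathcal E$ containing $\mathfrak a(x)$. Suppose also that $x\in B$ if and only if $E(x)\subset\ker\xi$. Then $\xi$ is separated.*

*Proof.* The relation $\mathfrak a(x)\subset E$ is closed, because $(x,\xi')\mapsto|\theta_{\xi'}(x)|$ is continuous. Since $\mathcal E$ is compact, the map $x\mapsto E(x)$ is continuous. Since $\mathcal E$ is totally disconnected, this map is constant on connected components. ∎

**5.3. The solvable case.** Let $V$ be an abelian ideal with $\mathfrak g/V$ nilpotent.

A nonzero linear form $\xi'$ on $\mathfrak g/[\mathfrak g,\mathfrak g]$ is $G$-invariant. By Lemma 3.3(2), $\theta_{\xi'}$ vanishes nowhere on $\Gamma_\infty$. So each subalgebra $\mathfrak a(x)$ surjects onto the abelianization of $\mathfrak g$, and hence onto the nilpotent algebra $\mathfrak g/V$. It follows that $\mathfrak a(x)\cap V$ is an ideal of $\mathfrak g$.

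Let $V_0$ be the largest ideal of $\mathfrak g$ contained in $V\cap\ker\xi$. Ideals are $G$-stable, so $\mathfrak a(x)\cap V\subset V_0$ for all $x\in GB$. For these $x$, the space $E(x)=\mathfrak a(x)+V_0$ has dimension $\dim\mathfrak g/V+\dim V_0$. Lemma 5.2 applies, with $\mathcal E$ the set of subspaces of this dimension containing $V_0$.

**5.4. Forms of $\mathfrak{sl}_2$.** Put $\mathfrak h=\ker\xi$. If the plane $\mathfrak h$ is not a subalgebra, Lemma 3.6 shows that $\mathfrak a(x)$ is a line for every $x\in GB$. Lemma 5.2 then applies with $\mathcal E=\mathbf P(\mathfrak g)$.

Otherwise $\mathfrak g\simeq\mathfrak{sl}_2(\mathbf Q_p)$ and $\mathfrak h$ is a Borel subalgebra. We claim that Lemma 5.2 applies for large $n$, with $\mathcal E=\operatorname{Ad}(G_n)\mathfrak h$.

If not, there are points $x_j\in\Gamma_\infty$ such that $\mathfrak a(x_j)$ is the intersection of two distinct Borel subalgebras, both tending to $\mathfrak h$. Let $Q$ be the Killing quadratic form, and let $e_j\in\mathfrak g_0$ be a primitive generator of $\mathfrak a(x_j)$. Then $e_j$ is semisimple and its two eigenlines have the same limit. Hence $Q(e_j)\ne0$ and $Q(e_j)\to0$.

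Regard $\theta$ as an element of $\mathfrak g\otimes R_1$. The section $Q(\theta)\in R_2$ is $G$-invariant. It is nonzero at each $x_j$, and it vanishes at any accumulation point of the $x_j$. This contradicts Lemma 3.3(2).

**5.5. Finite generation.** We now know that $A(K_\infty)\otimes\mathbf Q=A(K_n)\otimes\mathbf Q$ for some $n$. Let $\mathcal T$ be the torsion subgroup of $A(K_\infty)$. The cocycles $g\mapsto gP-P$ give an injection
$$A(K_\infty)/(A(K_n)+\mathcal T)\hookrightarrow H^1(G_n,\mathcal T[p^\infty]).$$
By Lazard's comparison theorem [La], the target is finite if $H^1(\mathfrak g,V_p\mathcal T)=0$.

In case 2, this vanishing is Whitehead's lemma. In case 1, we use that the connected algebraic monodromy group of $V_pA$ is semisimple [D1, 4.2.9]. Its action on $V_p\mathcal T$ is also solvable, hence trivial. So $V_p\mathcal T=0$ by the Lang–Néron theorem. This completes the proof of Theorem 1.1. ∎

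**5.6. Examples.** For a non-isotrivial elliptic curve $E$, the tower $K(E[p^\infty])$ has Lie algebra $\mathfrak{sl}_2$ and infinite inertia at the poles of $j(E)$. For a Kummer tower, we may assume that the $f_i$ are multiplicatively independent modulo constants. Their divisors are then linearly independent, so inertia spans the abelian Lie algebra. This proves Corollary 1.2.

For an example of case 3, let $f$ be a monic polynomial of degree $2g$ whose roots are algebraic integers, distinct modulo a prime above $2$. Let $A$ be the Jacobian of $y^2=f(x)(x-t)$ over $k(t)$. Its $2$-torsion is rational, and its monodromy is Zariski dense in $\mathrm{Sp}_{2g}$, with nontrivial unipotent monodromy at the roots of $f$ [KS, §10.1]. Therefore $A$ has finite rank over $k(t)(A[2^\infty])$.

## 6. Remarks and open questions

Ampleness cannot be weakened to nefness. By Shimura [Sm], an elliptic curve with complex multiplication by $\mathbf Q(i)$ occurs with unbounded multiplicity in the Jacobians of the curves $X(2^n)$. The corresponding constant curve therefore has infinite rank in the modular tower. Our argument does not decide the case of an abelian variety without isotrivial factor whose Hodge bundle has a flat summand.

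Theorem 4.2 applies to every Lie algebra, and it does not require ramification above $S$. However, we have verified its hypotheses only in the cases of Theorem 1.1. In higher rank, the subalgebras $\mathfrak a(x)$ can form longer chains along $\Gamma_\infty$, and we do not know how to dispense with separation in Step 1 of §4.8. The method also gives nothing for a tower on which $\theta$ vanishes for every $p$-adic embedding of $k$. We do not know whether an infinite $p$-adic Lie tower of this kind exists.
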